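\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem*{main}{Main Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Failure of Deift's Conjecture for Analytic Data]
{Failure of Deift's Conjecture for the KdV Equation with Analytic Quasiperiodic Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deift conjectured that almost periodic initial data evolve almost periodically in time under the KdV equation. We disprove this for arbitrarily small real analytic quasiperiodic data, at every frequency that is exponentially well approximated by rationals. For generic frequencies we obtain global smooth solutions that are not almost periodic in time, including solutions with initial data $a\cos x+b\cos\alpha x$.
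\end{abstract}

\maketitle

\section{Introduction}

The object of this paper is the Korteweg--de Vries equation
\begin{equation}\label{kdv}
u_t=-u_{xxx}+6uu_x,\qquad u(x,0)=Q(x,\alpha x),
\end{equation}
where $Q:\T^2\to\R$ is the profile, $\T=\R/2\pi\Z$, and $\alpha\in(0,1)\setminus\Q$ is the frequency. A \emph{solution} is a smooth real function on $\R\times[0,\infty)$ that is bounded, along with each of its derivatives, on every strip $0\le t\le T$. Its \emph{orbit} is the set $\{u(\cdot,t):t\ge0\}\subset L^\infty(\R)$.

Deift \cite{D1,D2} conjectured that almost periodic initial data give rise to solutions that are almost periodic in time. As usual, we understand this uniformly in $x$. Such a solution has a precompact orbit.

The conjecture holds for periodic data \cite{MT} and for rapidly approximated limit-periodic data \cite{Eg}. For small analytic $Q$ and Diophantine $\alpha$, global existence is due to Damanik and Goldstein \cite{DG}, and almost periodicity to Binder, Damanik, Goldstein and Luki\'c \cite{BDGL}. See \cite{EVY} for wider classes of reflectionless data, and \cite{LYZZ} for the Toda lattice. In these results, the operator $H=-d^2/dx^2+u(\cdot,0)$ has a thick, absolutely continuous spectrum.

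In the other direction, Damanik, Luki\'c, Volberg and Yuditskii \cite{DLVY} proposed a program for constructing a reflectionless counterexample; see \cite{DLS} for weaker notions of almost periodicity in the reflectionless setting. Chapouto, Killip and Vi\c{s}an \cite{CKV} then found a bounded solution that loses almost periodicity in space. Their mechanism is a loss of continuity inherited from the Airy equation, and it needs rough data. To our knowledge, the conjecture has remained open for smooth data.

We show that it fails even for small analytic data. Let $p_n/q_n$ be the convergents of $\alpha$, and let
$$
\beta(\alpha)=\limsup_{n\to\infty}\frac{\ln q_{n+1}}{q_n}.
$$
For $h>0$, let $\mathcal A_h$ be the Banach space of real $Q$ with $\sum|\hat Q(k)|e^{h(|k_1|+|k_2|)}<\infty$. The word \emph{generic} refers to a residual set.

\begin{main}
There is an absolute constant $C_0$ with the following property. Let $\alpha$ be irrational and $h>0$. Let $\mathcal U$ be the open set of $Q\in\mathcal A_h$ such that the spectrum of $H$ is disconnected and
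$$
C_0\big(h+\|Q\|_\infty^{1/2}\big)<\beta(\alpha).
$$
Then for generic $Q\in\mathcal U$, no solution of \eqref{kdv} has a precompact orbit. In particular, no solution is almost periodic in time.
\end{main}

If $\beta(\alpha)>0$ and $h$ is small, then $\mathcal U$ contains the profile $\varepsilon\cos\theta_1$ for every small $\varepsilon\ne0$. Hence there are arbitrarily small analytic counterexamples at every such frequency, and the theorem of \cite{BDGL} cannot do without an arithmetic condition. If $\beta(\alpha)=\infty$, there is no restriction on $h$ or on the size of $Q$.

The Main Theorem does not assert that a global solution exists. For generic frequencies it does.

\begin{cor}\label{cor}
Let $h>0$. For generic $\alpha$, and for generic $Q\in\mathcal A_h$ such that $H$ has disconnected spectrum, \eqref{kdv} has a solution $u(x,t)=U(x,\alpha x,t)$ with $U\in C^\infty(\T^2\times[0,\infty))$, and its orbit is not precompact.
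\end{cor}

The failure already occurs for a sum of two cosines. Let $\gamma_1(a)$ be the length of the first gap of the Mathieu operator $-d^2/dx^2+a\cos x$. It is positive for $a\ne0$.

\begin{thm}\label{two}
For almost every $(a,b)$ with $2|b|<\gamma_1(a)$, and for generic $\alpha\in(0,1/2)$, the initial datum $a\cos x+b\cos\alpha x$ has a solution that is quasiperiodic in $x$ at all times and whose orbit is not precompact.
\end{thm}

By the uniqueness theorem of \cite{CKV}, these data admit no other bounded solution, even in the weak sense. We say nothing about $\beta(\alpha)=0$. In particular, we leave open the case of large data with Diophantine frequency.

\medskip

Let us describe the argument. Fix a gap of $H$. The states below the gap form a conserved density, whose current we call the flux. If the orbit is precompact, then the total flux through two points differs by a bounded amount, however far apart the points are. Now add to the datum a mode $\delta\cos\nu x$, where $\nu=|q\alpha-p|\ll\delta$. Locally this is a constant, so Galilean invariance suggests that it changes the flux by a multiple of $\delta\cos\nu x$. The resulting shear, of a kind familiar from \cite{AK}, becomes large after a time of order $1/\delta$. For analytic data this time is exponential in $q$, and Gronwall's inequality would then require a doubly exponential approximation of $\alpha$.

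To reach every $\beta>0$ we use the strategy by which Avila and Damanik \cite{AD} proved absolute continuity of the integrated density of states for the almost Mathieu operator. When $\beta>0$, a periodic approximant is exponentially accurate, while its Floquet data degenerate at a much slower rate. The comparison with the approximant is made through the density of states, and Kotani's identities \cite{K} show that this averaged information suffices. Accordingly, we never prove that two solutions stay close. We prove that their local densities of states stay close to that of the approximant. A Kotani-type identity in the time direction and the maximum principle then force their fluxes to agree. That the mean currents are determined by the spectrum is the principle behind Whitham theory \cite{FFM} and the kinetic theory of solitons \cite{El}. Lemma~\ref{key} is a quantitative form of it.

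\section{Preliminaries}

\subsection{Weyl Functions}

Let $u$ be real and continuous with $|u|\le M$, where $M\ge1$, and let $H_u=-d^2/dx^2+u$. For $z\notin\sigma(H_u)$, let $\psi_\pm$ be the solutions of $H_u\psi=z\psi$ that decay at $\pm\infty$. Let $G(x,y;z)$ be the Green function, and put
$$
g=G(x,x;z),\qquad m=\psi_+'/\psi_+,\qquad \dot m=\partial_zm.
$$
As functions of $z$, both $m$ and $g$ map the upper half-plane $\HH$ to itself. For $z\in\HH$ we have $1/g=\psi_-'/\psi_--m$ and
\begin{equation}\label{ric}
m_x=u-z-m^2,\qquad g_x=1+2mg,\qquad \dot m=g+(g\dot m)_x.
\end{equation}
The last identity follows from the first two; compare \cite{JM}. We will also use the positive function
\begin{equation}\label{r}
r=\frac{\Im z}{\Im m}=\frac{|\psi_+(x)|^2}{\int_x^\infty|\psi_+|^2}.
\end{equation}

Let $\kappa=\sqrt{-z}$, with $\Re\kappa\ge0$. Since $(\Re\kappa)^2=(|z|-\Re z)/2$, the function $\Re\kappa$ is $1/2$-H\"older on $\C$ with constant $1$. If $\Re\kappa\ge2\sqrt M$, then $y=m+\kappa$ is obtained by contraction from $y(x)=-\int_x^\infty e^{-2\kappa(s-x)}(u-y^2)\,ds$. The same applies to $\psi_-$, and we get
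\begin{equation}\label{asym}
|m+\kappa|\le\frac M{\Re\kappa},\qquad |2\kappa g-1|\le\frac{2M}{(\Re\kappa)^2}\qquad(\Re\kappa\ge2\sqrt M).
\end{equation}

As in \cite{AD}, let $\phi(z)=(1+|z|^2)/(2\Im z)$. This is the hyperbolic cosine of the distance from $z$ to $i$ in $\HH$. By \eqref{asym}, the values of $m$ and $g$ at a suitable point $iY$ lie in a compact subset of $\HH$ depending only on $M$. The Schwarz--Pick lemma then gives $\phi(m),\phi(g)\le C\phi(z)$, and therefore
\begin{equation}\label{tame}
|m|+|g|+\frac1{\Im m}\le C\phi(z),\qquad
|\dot m|\le\frac1r\le\frac{C\phi(z)}{\Im z},\qquad r\le C(1+|z|^2)
\end{equation}
for $z\in\HH$, with $C=C(M)$.

Suppose that $|u|,|v|\le M$, and that $|u-v|\le\varepsilon$ on $[x,x+R]$. Let $K$ bound $1/r$ for both potentials. Then
\begin{equation}\label{local}
|m_u(x)-m_v(x)|\le K\varepsilon+2MK^2/R.
\end{equation}
Indeed, normalize $\psi_{+,u}$ and $\psi_{+,v}$ to equal $1$ at $x$. The left side is then $|\int_x^\infty(u-v)\psi_{+,u}\psi_{+,v}|$, and $\int_{x+s}^\infty|\psi_+|^2\le Ke^{-s/K}$ by \eqref{r}.

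\subsection{The KdV Flow}

Let $u$ be a solution of KdV. The equation $H_u\psi=z\psi$ is compatible with
$$
\psi_t=(2u+4z)\psi_x-u_x\psi=-4\psi_{xxx}+6u\psi_x+3u_x\psi.
$$
This is a linear differential equation in $t$ for $(\psi,\psi_x)$, whose matrix is traceless and bounded in $x$. It therefore preserves Wronskians and exponential dichotomies. So $\sigma(H_u)$ does not depend on $t$, and we may let $\psi_\pm$ evolve by this equation. We obtain
\begin{equation}\label{mt}
m_t=\big((2u+4z)m-u_x\big)_x,\qquad g_t=(2u+4z)g_x-2u_xg.
\end{equation}
By \eqref{ric} and \eqref{mt}, we have $(g\dot m)_t=(2u+4z)(\dot m-g)+4gm_x$ and $g_{xx}=2m+4(u-z)g-2gm_x$. Hence
\begin{equation}\label{zder}
\partial_z\big[(2u+4z)m\big]=2g_{xx}+(12z-6u)g+(g\dot m)_t.
\end{equation}
Differentiating in $x$ gives the classical conservation law (see, for instance, \cite{KV})
\begin{equation}\label{gt}
g_t=\big(2g_{xx}+(12z-6u)g\big)_x.
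\end{equation}

Next, let $z\in\HH$, $E=\Re z$ and $F=\int_x^\infty|\psi_+|^2$. Using $\Re(\bar\psi\psi_{xx})=(u-E)|\psi|^2$, we find
$$
\partial_t|\psi|^2=\partial_x\big[(12E-6u)|\psi|^2+2(|\psi|^2)_{xx}\big],
$$
so that $F_t=(12E-6u)F_x+2F_{xxx}$. We also have $(\ln F)_x=-r$ and $\ln F=\ln|\psi_+|^2-\ln r$. Therefore
\begin{align}
-2\Re m&=r-(\ln r)_x,\label{kx}\\
-2\Re\big[(2u+4z)m\big]&=(12E-6u)r+2r^3-(\ln r)_t-(2u+3r^2-2r_x)_x.\label{kt}
\end{align}
The average of \eqref{kx} is Kotani's formula for the Lyapunov exponent \cite{K}, and \eqref{kt} is its counterpart in time.

\subsection{States Below a Gap}\label{gap}

Suppose that $|u|\le M$, $E_0>-M$ and $\dist(E_0,\sigma(H_u))\ge\gamma$, where $0<\gamma\le1$. Let $\Gamma$ be the positively oriented circle with diameter $[-M-1,E_0]$. Define the density and the flux by
\begin{equation}\label{flux}
\rho=-\frac1{2\pi i}\oint_\Gamma g\,dz,\qquad
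j=-\frac1{2\pi i}\oint_\Gamma\big(2g_{xx}+(12z-6u)g\big)\,dz.
\end{equation}
Thus $\rho\ge0$ is the diagonal of the kernel of the spectral projection onto $(-\infty,E_0)$. Near $\Gamma$, the Combes--Thomas estimate bounds $G$ and $\partial_x\partial_yG$ off the diagonal by $Ce^{-c|x-y|}$. Since $g_{xx}=2(u-z)g+2\lim_{y\to x}\partial_x\partial_yG$, the functions $g$, $g_{xx}$, $\rho$ and $j$ are bounded in terms of $M$, $E_0$ and $\gamma$. For a solution of KdV, \eqref{gt} gives
\begin{equation}\label{cons}
\rho_t=j_x.
\end{equation}

If $u$ solves KdV, then so does $\tilde u(x,t)=u(x+6ct,t)+c$. For $|c|<\gamma$, its flux is
\begin{equation}\label{gal}
\tilde\jmath(x,t)=(j+6c\rho)(x+6ct,t).
\end{equation}

\subsection{Periodic Case}

Let $v$ have period $\ell\ge1$, with $|v|\le B$. Its Lyapunov exponent $L=L_v$ is continuous and nonnegative on $\C$. It vanishes on $\sigma(H_v)$, is harmonic elsewhere, and is even and increasing in $|\Im z|$. On $\HH$, it is the mean of $-\Re m$. Moreover,
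\begin{equation}\label{Lbound}
\Re\kappa-2\sqrt B\le L(z)\le\Re\kappa+\sqrt{2B}.
\end{equation}
The lower bound follows from \eqref{asym}, whose proof works for any bound on the potential. For the upper bound, use the variables $\psi'\pm\kappa\psi$ if $|\kappa|\ge\sqrt B$, and the estimate $|v-z|\le2B$ otherwise.

\begin{lemma}\label{band}
If $E\in\sigma(H_v)$ and $0<\eta\le\ell^{-2}/2$, then $L(E+i\eta)\le4e^{2\sqrt B\ell}\sqrt\eta$.
\end{lemma}

\begin{proof}
The discriminant is $\Delta=\zeta+\zeta^{-1}$, where $|\zeta|=e^{\ell L}$. On the disk $|z-E|\le\ell^{-2}$ we have $\Re\kappa\le\sqrt B+1/\ell$, so $|\Delta|\le6e^{3\sqrt B\ell}$ by \eqref{Lbound}. Since $\Delta(E)\in[-2,2]$, Cauchy's estimate shows that at $E+i\eta$,
$$
(\ell L)^2\le2\cosh(\ell L)-2\le\dist(\Delta,[-2,2])\le12\ell^2e^{3\sqrt B\ell}\eta.\qedhere
$$
\end{proof}

\section{Proof of the Main Theorem}

For a solution as in \S\ref{gap}, define the discrepancy
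$$
D(u)=\sup_{t\ge0}\ \sup_{x_0,x_1}\Big|\int_0^t\big(j(x_1,s)-j(x_0,s)\big)\,ds\Big|.
$$
By \eqref{cons}, the integral equals $\int_{x_0}^{x_1}(\rho(x,t)-\rho(x,0))\,dx$.

\begin{lemma}\label{disc}
If the orbit of $u$ is precompact, then $D(u)<\infty$.
\end{lemma}

\begin{proof}
Let $w$ and $w+f$ be points of the orbit with $\|f\|_\infty\le\gamma/2$. Along the segment $w+sf$, $0\le s\le1$, the spectrum stays at distance at least $\gamma/2$ from $E_0$, and
$$
\partial_s\rho(x)=\int k(x,y)f(y)\,dy,\qquad k(x,y)=\frac1{2\pi i}\oint_\Gamma G(x,y;z)^2\,dz.
$$
We have $|k|\le Ce^{-c|x-y|}$. Also $\int k(x,y)\,dx=0$, because $\int G(x,y;z)^2\,dx=\partial_zG(y,y;z)$. So for every bounded interval $I$,
$$
\int_I\partial_s\rho\,dx=\int_{x\in I}\int_{y\notin I}k(x,y)f(y)\,dy\,dx-\int_{x\notin I}\int_{y\in I}k(x,y)f(y)\,dy\,dx.
$$
The right side is bounded independently of $I$.

Now choose a finite $\gamma/2$-net $\{u(\cdot,t_i)\}$ in the orbit. For each $t$, there is an $i$ such that $\int_I(\rho(x,t)-\rho(x,t_i))\,dx=O(1)$. Finally, $|\int_I(\rho(x,t_i)-\rho(x,0))\,dx|\le2t_i\sup|j|$.
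\end{proof}

Fix $\chi\in C_c^\infty(-1,1)$ with $\chi\ge0$ and $\int\chi=1$. Given $R$ and $T$, let
$$
\av f_{x_0}=\frac1{RT}\int_0^T\!\!\int_\R\chi\Big(\frac{x-x_0}R\Big)f(x,t)\,dx\,dt.
$$

\begin{lemma}\label{key}
There is an absolute constant $A\ge2$ with the following property. Let $0<\tau<1/2$, and put
$$
\eta=\tau^{30},\qquad T=\tau^{-A},\qquad R=\tau^{-2A}.
$$
Let $v$ be continuous and periodic, with $|v|\le M$ and period at most $1/\tau$, and suppose that
\begin{equation}\label{hyp}
L_v(E+i\eta)\le\eta^{1/3}\quad\text{for all }E\in\sigma(H_v).
\end{equation}
Let $u_1,u_2$ be solutions of KdV as in \S\ref{gap}, with the same $M,E_0,\gamma$, and suppose that
$$
|u_i(x,0)-v(x)|\le\tau^A\quad\text{for }|x-x_0|\le2R,\ i=1,2.
$$
Then their fluxes satisfy $|\av{j_1}_{x_0}-\av{j_2}_{x_0}|\le C\tau$, where $C=C(M,E_0,\gamma)$.
\end{lemma}

The proof of this lemma occupies the next section. We now deduce the Main Theorem, with $C_0=4(3A+1)$.

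For $n\ge1$ and rational $E_0$ and $\gamma\in(0,1/2)$, let $S=S(n,E_0,\gamma)$ be the set of $Q\in\mathcal U$ with the following properties:
\begin{itemize}
\item $\dist(E_0,\sigma(H))\ge2\gamma$, and there is spectrum below $E_0$;
\item \eqref{kdv} has a solution with $|u|\le n$ and $D(u)\le n$.
\end{itemize}
By Lemma~\ref{disc}, these countably many sets cover all $Q\in\mathcal U$ that admit a precompact orbit. It is therefore enough to show that each of them is nowhere dense.

Suppose that $S$ is dense in a nonempty open set $O$. Fix $Q\in S\cap O$, and let $u$ be the corresponding solution. Put $s=4(h+\|Q\|_\infty^{1/2})$. Since $\beta(\alpha)>(3A+1)s$, there are convergents $p/q$ with $q$ arbitrarily large such that
$$
\nu:=|q\alpha-p|\le\tau^{3A+1},\qquad\text{where }\tau=e^{-sq}.
$$
Let $\delta=e^{-3hq}$. Then $\tau=o(\delta)$ as $q\to\infty$, and $\delta\cos(p\theta_1-q\theta_2)\to0$ in $\mathcal A_h$. For large $q$ we can thus find $Q^*\in S$ within uniform distance $\nu$ of $Q+\delta\cos(p\theta_1-q\theta_2)$. Its solution $u^*$ satisfies
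$$
|u^*(x,0)-u(x,0)-\delta\cos\nu x|\le\nu.
$$

Let $x_0=0$, $x_1=\pi/\nu$, $c_0=\delta$ and $c_1=-\delta$. For $i=0,1$, set
$$
v_i(x)=Q\big(x,\alpha x_i+\tfrac pq(x-x_i)\big)+c_i,\qquad
\tilde u_i(x,t)=u(x+6c_it,t)+c_i.
$$
The function $v_i$ has period $2\pi q\le1/\tau$. On $|x-x_i|\le2R$, both $u^*(x,0)$ and $\tilde u_i(x,0)$ differ from $v_i$ by $O(\nu R)=O(\tau^{A+1})$. For large $q$ we have
$$
4e^{4\pi q\|v_i\|_\infty^{1/2}}\le e^{5sq}=\eta^{-1/6},
$$
so Lemma~\ref{band} gives \eqref{hyp} for $v_i$.

We can therefore apply Lemma~\ref{key} to $u^*$ and $\tilde u_i$, with $M=n+1$. Together with \eqref{gal} and $T/R\le\tau$, it gives
\begin{equation}\label{shear}
\av{j^*}_{x_i}=\av j_{x_i}+6c_i\av\rho_{x_i}+O(\tau),\qquad i=0,1.
\end{equation}

The function $\rho(\cdot,0)$ is quasiperiodic, nonnegative and not identically zero. Its mean $N$, which is the integrated density of states at $E_0$, is therefore positive. By \eqref{cons} and unique ergodicity, $\av\rho_{x_i}=N+o(1)$. On the other hand, the bounds on the discrepancies give
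$$
|\av j_{x_0}-\av j_{x_1}|\le n/T,\qquad|\av{j^*}_{x_0}-\av{j^*}_{x_1}|\le n/T.
$$
Subtracting the two relations \eqref{shear}, we conclude that
$$
12\delta(N+o(1))\le2n/T+O(\tau)=o(\delta).
$$
This contradiction proves the Main Theorem.

\section{Proof of Lemma \ref{key}}

We may assume that $x_0=0$ and that $\tau$ is small. Write $\av\cdot=\av\cdot_0$, $L=L_v$ and $\Sigma=\sigma(H_v)$, and put
$$
Z=\tau^{-2},\qquad \mathcal R=\{z:|z|\le2Z,\ \Im z\ge\eta\}.
$$
Constants may depend on $M,E_0,\gamma$. Call a quantity \emph{tame} if it is $O(\tau^{-c})$, and \emph{negligible} if it is $O(\tau^{A-c})$. Here $c$ is an absolute constant that does not depend on $A$. We write $X\approx Y$ if $X-Y$ is negligible. Only finitely many values of $c$ occur, and we choose $A$ so large that every negligible quantity below is $O(\tau)$.

By \eqref{tame}, the functions $m$, $\dot m$, $g$, $r$ and $1/r$ are tame on the $\eta/2$-neighborhood of $\mathcal R$. If $f$ is tame, then $\av{f_x}$, $\av{f_{xx}}$ and $\av{f_t}$ are negligible, by integration by parts. We omit the index $i$ in statements that hold for both solutions.

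\subsection{The Floquet Exponents}

Define the holomorphic functions
$$
W(z)=-\av m,\qquad\Omega(z)=-\av{(2u+4z)m}.
$$
They are local Floquet exponents in space and in time. By \eqref{mt} and $T/R=\tau^A$, we have $\av m\approx\av{m(\cdot,0)}$. By \eqref{local}, $\av{m(\cdot,0)}\approx\av{m_v}$. The function $m_v$ differs from its mean by the derivative of a tame function. Arguing in the same way with $u_t=(3u^2-u_{xx})_x$, we obtain
\begin{equation}\label{W}
W_1\approx W_2,\qquad\Re W\approx L,\qquad\av{u_1}\approx\av{u_2}
\end{equation}
on the $\eta/2$-neighborhood of $\mathcal R$.

Averaging \eqref{kx} gives $\av r\approx2L$. In $\mathcal R$ we have $|12E-6u|+2r^2\le CZ^4$, by \eqref{tame}. Since $r>0$, averaging \eqref{kt} shows that $|\Re\Omega|$ is at most $CZ^4L$ plus a negligible term. As $Z^4\eta^{1/3}=\tau^2$, the hypothesis \eqref{hyp} yields
\begin{equation}\label{Om}
|\Re\Omega(E+i\eta)|\le C\tau\qquad\text{for }E\in\Sigma\cap[-M,Z].
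\end{equation}

\subsection{Logarithmic Potentials}

Let $f(x,t)$ be real with $|f|\le2M$. By \eqref{asym},
$$
2\kappa\av{fg}-\av f=O((\Re\kappa)^{-2})\qquad(\Re\kappa\ge2\sqrt M).
$$
Integrating along horizontal rays in the $\kappa$-plane, we find a unique holomorphic function $\Phi[f]$ on $\HH$ such that
\begin{equation}\label{Phi}
\partial_z\Phi[f]=-\av{fg},\qquad\Phi[f]=\av f\kappa+O(1/\Re\kappa)\quad(\Re\kappa\ge2\sqrt M).
\end{equation}
It is linear in $f$. Let $P[f]=\Re\Phi[f]$, and for $z=E+iy\in\C$ let $z^\eta=E+i(|y|+\eta)$.

If $f\ge0$, then $\partial_yP[f]=\Im\av{fg}\ge0$. This has two consequences. First, $z\mapsto P[f](z^\eta)$ is subharmonic on $\C$. Second,
\begin{equation}\label{up}
P[f]\le\av f\Re\kappa+C\quad\text{on }\HH.
\end{equation}
To see \eqref{up} where $\Re\kappa<2\sqrt M$, move vertically upwards until $\Re\kappa=2\sqrt M$, and then use \eqref{Phi}.

We now relate these potentials to the Floquet exponents. Averaging \eqref{ric} and \eqref{zder} gives
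\begin{equation}\label{ders}
\partial_zW\approx-\av g,\qquad\partial_z\Omega\approx-12z\av g+6\av{ug}.
\end{equation}
At the point $iZ$, both $W$ and $\Phi[1]$ equal $\kappa+O(\tau)$. The region $\mathcal R$ is convex and has tame diameter, so $\Phi[1]=W+O(\tau)$ on $\mathcal R$. Thus
\begin{equation}\label{P1}
P[1]=L+O(\tau)\quad\text{on }\mathcal R.
\end{equation}

By \eqref{W}, \eqref{ders} and Cauchy's estimate, $\av{g_1}\approx\av{g_2}$ on $\mathcal R$. Hence the function
$$
\Omega_1-\Omega_2+6\big(\Phi_1[u_1]-\Phi_2[u_2]\big)
$$
has negligible derivative on $\mathcal R$. At $iZ$ we have $\Omega=4zW+2\av u\kappa+O(\tau)$ and $\Phi[u]=\av u\kappa+O(\tau)$. By \eqref{W}, the function is therefore $O(\tau)$ at $iZ$, and hence on all of $\mathcal R$. Put
$$
X=P_1[u_1]-P_2[u_2].
$$
Then \eqref{Om} shows that
\begin{equation}\label{X}
|X(E+i\eta)|\le C\tau\qquad\text{for }E\in\Sigma\cap[-M,Z].
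\end{equation}

\subsection{The Maximum Principle}

We next extend \eqref{X} away from $\Sigma$. Let $\lambda=2M+\av{u_1}-\av{u_2}$, so that $\lambda\ge0$ and $\lambda\approx2M$. Define
\begin{align*}
V(z)&=P_1[M+u_1](z^\eta)+P_2[M-u_2](z^\eta)-\lambda L(z)\\
&=X(z^\eta)+M\big(P_1[1]+P_2[1]\big)(z^\eta)-\lambda L(z).
\end{align*}
The first line shows that $V$ is continuous on $\C$ and subharmonic off $\Sigma$. By \eqref{up} and \eqref{Lbound}, it also shows that $V\le C$ everywhere. The second line, with \eqref{hyp}, \eqref{P1} and \eqref{X}, shows that $V\le C\tau$ on $\Sigma\cap[-M,Z]$.

To deal with high energies, consider the barrier
$$
B(z)=L(z)+\sqrt{Z+M}-\Re\sqrt{Z-z}.
$$
It is continuous, bounded below by \eqref{Lbound}, and harmonic off $\Sigma\cup[Z,\infty)$. It is nonnegative on $\Sigma\cap[-M,Z]$, and at least $\sqrt Z=1/\tau$ on $[Z,\infty)$. So for a suitable $C$, the function $V-C\tau(1+B)$ is nonpositive on $\Sigma\cup[Z,\infty)$. It is also subharmonic off this set and bounded above. Since the point at infinity is polar, the maximum principle gives $V\le C\tau(1+B)$ on $\C$.

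Let $\mathcal D$ be the set of points within distance $1$ of the disk bounded by $\Gamma$. On $\mathcal D$ we have $B\le L+|z+M|^{1/2}\le C$, and so $V\le C\tau$. Moreover, $P[1](z^\eta)\ge L(z)-C\tau$, by \eqref{P1} and the monotonicity of $L$. The second formula for $V$ now gives $X(z^\eta)\le C\tau$. Exchanging $u_1$ and $u_2$, we conclude that
\begin{equation}\label{XD}
|X(z^\eta)|\le C\tau\qquad\text{for }z\in\mathcal D.
\end{equation}

\subsection{Conclusion}

The $\gamma$-neighborhood of $\Gamma$ meets neither $\sigma(H_{u_1})$ nor $\sigma(H_{u_2})$, and $g$ is real at its real points. Hence the even extension of each $P[f]$ is harmonic there. Its gradient has modulus $|\av{fg}|$, which is bounded on the $3\gamma/4$-neighborhood.

By \eqref{XD} and \eqref{P1}, the harmonic functions $X$ and $P_1[1]-P_2[1]$ are therefore $O(\tau)$ on the $\gamma/2$-neighborhood of $\Gamma$. The interior gradient estimate gives
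$$
|\av{u_1g_1}-\av{u_2g_2}|+|\av{g_1}-\av{g_2}|\le C\tau\quad\text{on }\Gamma.
$$
Since $\av{g_{xx}}=O(R^{-2})$ on $\Gamma$, formula \eqref{flux} yields $|\av{j_1}-\av{j_2}|\le C\tau$. Lemma~\ref{key} is proved.

\section{Proofs of Corollary \ref{cor} and Theorem \ref{two}}

\subsection{Global Solutions}

For any $\alpha\in(0,1)$, rational or not, let $\partial=\partial_{\theta_1}+\alpha\partial_{\theta_2}$. Consider on $\T^2$ the equation
\begin{equation}\label{torus}
U_t=-\partial^3U+6U\partial U,\qquad U(\cdot,0)=Q.
\end{equation}
For every $\xi\in\T^2$, the function $u_\xi(x,t)=U(\xi+(x,\alpha x),t)$ then solves KdV.

\begin{lemma}\label{exist}
Fix $T>0$. The pairs $(Q,\alpha)\in\mathcal A_h\times(0,1)$ for which \eqref{torus} has a smooth solution on $[0,T]$ form an open set. This set contains all pairs with $\alpha$ rational, and on it the solution depends continuously on $(Q,\alpha)$ in the uniform norm.
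\end{lemma}

\begin{proof}
The operator $\partial^3$ is skew-adjoint on each $H^s(\T^2)$. The usual energy method therefore gives a unique local solution, which remains smooth as long as its $H^3$ norm is bounded.

Let $U_0$ be a smooth solution on $[0,T]$ for $(Q_0,\alpha_0)$, and let $d=\|U-U_0\|_{H^3}$. The same method gives $d'\le C(d+d^2+|\alpha-\alpha_0|)$, with $C$ depending on $\sup_t\|U_0\|_{H^6}$. This proves openness and continuity.

If $\alpha$ is rational, then the orbits of $\partial$ are circles, and \eqref{torus} is a smooth family of periodic KdV equations. The periodic flow is global and depends smoothly on the data in each Sobolev space \cite{KP}.
\end{proof}

By Lemma~\ref{exist}, \eqref{torus} has a global smooth solution for generic $(Q,\alpha)$. By the Kuratowski--Ulam theorem, for generic $\alpha$ this holds for generic $Q$. Since generic $\alpha$ satisfy $\beta(\alpha)=\infty$, Corollary~\ref{cor} follows from the Main Theorem.

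\subsection{Frequencies of Periodic Solutions}

We use the following facts from \cite[Chapters III and IV]{KP} about smooth real potentials of period one and mean zero. Other periods are reduced to this case by scaling. Let $\gamma_n$ be the length of the $n$-th gap.
\begin{enumerate}
\item The actions $I=(I_n)$ form a real analytic, translation invariant map into a weighted $\ell^1$ space. We have $I_n=\zeta_n\gamma_n^2$, where $\zeta_n$ is real analytic, translation invariant and positive.
\item The KdV frequencies $\omega_n$ are real analytic functions of the actions, and $\omega_n=(2\pi n)^3-6I_n+O(\|I\|^2)$.
\item If the $n$-th gap is open, then the $n$-th angle advances with speed $\omega_n$. It differs by a bounded amount from the angular position of the Dirichlet eigenvalue on the circle that doubly covers this gap.
\end{enumerate}

\begin{lemma}\label{freq}
Let $q$ be prime and $1\le p<q/2$. For almost every $(a,b)\in\R^2$, the frequency $\omega_q$ of the $2\pi q$-periodic potential $a\cos x+b\cos(px/q+\theta)$ is not constant in $\theta$.
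\end{lemma}

\begin{proof}
By analyticity in $(a,b)$, it suffices to find one such pair. After scaling, consider $2\varepsilon\cos qy+2\varepsilon\cos(py+\theta)$ with $\varepsilon>0$ small.

The edges of the $q$-th gap arise from the modes $e^{\pm iqy/2}$. Eliminating the other Fourier modes, we see that they solve
$$
E=q^2/4+d(E)\pm|e(E)|.
$$
Here $d$ and $e$ are convergent sums over walks on $\Z$ with steps $\pm q$ and $\pm p$. The walks go from $0$ to $0$ for $d$, and from $0$ to $q$ for $e$, and they avoid $\{0,q\}$ in between. Each step $\pm q$ has weight $\varepsilon$, and each step $\pm p$ has weight $\varepsilon e^{\pm i\theta}$. Each intermediate vertex $n$ has weight $(E-(n-q/2)^2)^{-1}$. In particular, $e=\varepsilon+O(\varepsilon^2)$, while $d$, $\partial_Ed$ and $\partial_Ee$ are $O(\varepsilon^2)$.

The net number of steps $p$ in any such walk is a multiple of $q$. It follows that $\partial_\theta d=O(\varepsilon^{p+q})$. It also follows that the shortest walks through which $e$ depends on $\theta$ consist of $q$ steps $+p$ and $p-1$ steps $-q$. At $E=q^2/4$, they contribute $c\,\varepsilon^{p+q-1}e^{iq\theta}$, where
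$$
c=\sum_{\text{such walks}}\ \prod_{\text{intermediate }n}\frac1{n(q-n)}.
$$
Consequently,
$$
\partial_\theta\gamma_q^2=-8qc\,\varepsilon^{p+q}\sin q\theta+O(\varepsilon^{p+q+1}).
$$

For any translation invariant analytic function of the potential, the Taylor coefficients in $\varepsilon$ of order less than $p+q$ do not depend on $\theta$. Thus $\partial_\theta\zeta_q$ and $\partial_\theta I$ are $O(\varepsilon^{p+q})$, while $I=O(\varepsilon^2)$. By (1) and (2), $\partial_\theta\omega_q$ is a nonzero multiple of $\partial_\theta\gamma_q^2$, up to $O(\varepsilon^{p+q+1})$. It remains to show that $c\neq0$, which we do by reducing modulo $q$.

At a vertex reached after $s$ steps $+p$, with $0<s<q$, we have $n(q-n)\equiv-(sp)^2\not\equiv0\pmod q$. Every other intermediate vertex lies either $r$ steps $-q$ after the start or $r$ steps $-q$ before the end, with $1\le r\le p-1$. There $n(q-n)=-r(r+1)q^2$, and $r(r+1)$ is prime to $q$.

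A walk has at most $p-1$ vertices of the second kind. It has exactly $p-1$ if and only if its steps $+p$ are consecutive. For these walks, the vertices of the first kind contribute $1$ modulo $q$, by the theorems of Wilson and Fermat. Hence $(-q^2)^{p-1}c$ is $q$-integral, and
$$
(-q^2)^{p-1}c\equiv\sum_{r=0}^{p-1}\frac1{r!\,(r+1)!\,(p-1-r)!\,(p-r)!}=\frac1{p!^2}\binom{2p}{p-1}\pmod q.
$$
This is nonzero because $2p<q$.
\end{proof}

\subsection{Two Cosines}

Fix $(a,b)$ with $2|b|<\gamma_1(a)$ such that the conclusion of Lemma~\ref{freq} holds for all admissible $p/q$. This excludes a set of measure zero, and the admissible fractions are dense in $(0,1/2)$. Let $Q=a\cos\theta_1+b\cos\theta_2$, and let $E_0$ be the midpoint of the first Mathieu gap. For all $\alpha$, $\xi$ and $t$, the spectrum of the operator with potential $u_\xi(\cdot,t)$ lies at distance at least $\gamma_1(a)/2-|b|>0$ from $E_0$.

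Let $\vartheta(\xi,t)\in\R/\pi\Z$ be the direction of $(\psi_+,\psi_+')$ at $x=0$, for this potential at energy $E_0$. For uniformly bounded potentials with this distance to the spectrum, the direction depends uniformly continuously on the potential, in the topology of locally uniform convergence. Let $\Theta(\xi,t)\in\R$ be the increment of a continuous lift of $\vartheta(\xi,\cdot)$ over $[0,t]$.

Let $O_n$ be the set of $\alpha\in(0,1/2)$ for which the solution of \eqref{torus} exists up to some time $t\ge n$ at which the oscillation of $\Theta(\cdot,t)$ over $\T^2$ exceeds $n$. This set is open by Lemma~\ref{exist}.

We claim that $O_n$ contains every admissible $p/q$. For $\alpha=p/q$, the energy $E_0$ lies in the $q$-th gap of each $u_\xi$. This is clear for $b=0$, and follows in general by continuity in $b$. The function $\psi_+$ vanishes at $x=0$ exactly when the Dirichlet eigenvalue passes through $E_0$ on the sheet corresponding to $\psi_+$. So $\vartheta$ winds around $\R/\pi\Z$ at the same rate as that eigenvalue winds around its circle. By (3),
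$$
|\Theta(\xi,t)|=\tfrac12|\omega_q(\xi)|\,t+O(1).
$$
By Lemma~\ref{freq}, the continuous function $\omega_q(\xi)$ is not constant, and so neither is its modulus. The claim follows.

Hence a generic $\alpha\in(0,1/2)$ is irrational and belongs to every $O_n$. For such $\alpha$ the solution is global, and the oscillation of $\Theta(\cdot,t)$ is unbounded in $t$. Since $\alpha$ is irrational, the map $U\mapsto u_0$ is an isometry of $C(\T^2)$ into $L^\infty(\R)$. If the orbit were precompact, then the functions $U(\cdot,t)$ would be bounded and equicontinuous, and the maps $\vartheta(\cdot,t)$ would be equicontinuous as well. The continuous lifts $\Theta(\cdot,t)$ of $\vartheta(\cdot,t)-\vartheta(\cdot,0)$ would then have bounded oscillation. This contradiction proves Theorem~\ref{two}.

\end{document}
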